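\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On the optimal Khintchine--Kahane inequality for distant moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant in the Khintchine--Kahane inequality between the $p$th and $q$th moments, over all normed spaces, whenever $0<q\le 2$ and $p/q$ exceeds an absolute constant. In particular, Kwapień's conjecture holds for every $p$ once $q$ is small enough. For fixed $q<1$ and large $p$, equality is attained by a simple random walk with a number of steps of order $p^{2/(1-q)}$, which beats both the Gaussian and the sum of two signs.
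\end{abstract}

\maketitle

\section{Introduction}

Let $\ve_1,\ve_2,\ldots$ be independent symmetric random signs. We write $S_a=\sum_i a_i\ve_i$ for $a\in\R^N$, $S_n=\ve_1+\ldots+\ve_n$, and $\|X\|_p=(\E|X|^p)^{1/p}$. For $0<q<p$, let $C_{p,q}$ be the least constant such that $\|S_a\|_p\le C_{p,q}\|S_a\|_q$ for all $N$ and $a$. Let $K_{p,q}$ be the least constant such that
\[
\|f\|_p\le K_{p,q}\|f\|_q,\qquad f=\Big\|\sum_{i=1}^N\ve_iv_i\Big\|,
\]
for all vectors $v_i$ in all normed spaces. These constants are finite by the theorems of Khintchine \cite{K23} and Kahane \cite{K64}. There are two basic problems about them. One is to compute $C_{p,q}$. The other is Kwapień's conjecture that $K_{p,q}=C_{p,q}$ for all exponents.

We recall the main published results. The scalar constants with $p=2$ or $q=2$ were found by Whittle \cite{W60}, Szarek \cite{S76} and Haagerup \cite{H81}. Nayar and Oleszkiewicz \cite{NO12} treated all pairs of even exponents. Barański, Murawski, Nayar and Oleszkiewicz \cite{BMNO}, whose article is our starting point, computed $C_{p,4}$ for $p\ge4$, and Gao and Qian \cite{GQ26} solved the corresponding problem with a fixed number of summands for $p\ge5$. For normed spaces, Latała and Oleszkiewicz \cite{LO94} proved that $K_{2,1}=\sqrt2$, which by H\"older's inequality gives
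\begin{equation}\label{eq:LO}
K_{p,q}=2^{1/q-1/p}\qquad\text{for } q\le1,\ q<p\le2 .
\end{equation}
Kwapień, Latała and Oleszkiewicz \cite{KLO96} proved that $K_{4,2}=3^{1/4}$, and Oleszkiewicz \cite{O14} studied the asymptotics of $K_{p,q}$ for large $p$. Each of the dimension independent constants just listed equals
\[
D_{p,q}=\max\big\{2^{1/q-1/p},\ \gamma_p/\gamma_q\big\},
\]
where $\gamma_p=\|G\|_p$ for a standard Gaussian $G$. The two terms come from $S_2$ and from $S_n$ with $n\to\infty$. If we allow the intermediate even lengths as well, we get
\[
B_{p,q}=\sup_{n\ \mathrm{even}}\frac{\|S_n\|_p}{\|S_n\|_q},\qquad D_{p,q}\le B_{p,q}\le C_{p,q}\le K_{p,q}.
\]
Our main result solves both problems when $q\le2$ and the exponents are far apart.

\begin{theorem}\label{thm:main}
There is an absolute constant $\Lambda$ such that for all $0<q\le2$ and $p\ge\Lambda q$,
\[
K_{p,q}=C_{p,q}=B_{p,q}.
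\]
\end{theorem}

\begin{cor}
There is $q_*>0$ such that $K_{p,q}=C_{p,q}=B_{p,q}$ for all $0<q\le q_*$ and all $p>q$.
\end{cor}

\noindent To see this, take $q_*=\min\{1,2/\Lambda\}$, and use \eqref{eq:LO} for $p\le2$ and Theorem \ref{thm:main} for $p\ge2$. Thus the pairs with $q\le2$ that we do not cover lie in a compact subset of $(0,\infty)^2$. We do not compute $\Lambda$, and we do not treat $q>2$. We conjecture that the formula of Theorem \ref{thm:main} holds for all $0<q<p$.

The next theorem locates the supremum. It shows that below the exponent $1$ the best constant is in general larger than $D_{p,q}$.

\begin{theorem}\label{thm:values}
\leavevmode
\begin{enumerate}
\item[(a)] If $1\le q\le2$ and $p$ exceeds an absolute constant, then $K_{p,q}=\gamma_p/\gamma_q$.
\item[(b)] Fix $0<q<1$ and put
\[
b_q=\frac{2^{q/2}\sqrt{2\pi}\,\zeta(1+q)}{\pi^{1+q}\,\Gamma(1-q/2)},\qquad n_*=\Big(\frac{p}{6(1+q)b_q}\Big)^{\frac2{1-q}} .
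\]
As $p\to\infty$, the constant $K_{p,q}$ is attained by $S_n$ for some even $n=(1+o(1))n_*$, and
\[
K_{p,q}=\frac{\gamma_p}{\gamma_q}\Big(1+\Big(\frac{1-q}2+o(1)\Big)b_q\,n_*^{-\frac{1+q}2}\Big).
\]
\item[(c)] Let $\vartheta=\exp(1+\E\log G^2)=0.763\ldots$ and fix $\epsilon\in(0,1)$. For all sufficiently small $q$, the equality $K_{p,q}=2^{1/q-1/p}$ holds if $q<p\le(1-\epsilon)\vartheta4^{1/q}$ and fails if $p\ge(1+\epsilon)\vartheta4^{1/q}$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} rests on two propositions. The first is where the even random walks appear. Here and below $|a|$ is the Euclidean norm.

\begin{proposition}\label{prop:small}
There are absolute constants $p_0,\delta_0>0$ such that $\|S_a\|_p\le B_{p,q}\|S_a\|_q$ whenever $p\ge p_0$, $0<q<2$ and $\|a\|_\infty\le\delta_0q|a|$.
\end{proposition}

\noindent As in \cite{H81}, we estimate the $q$th moment through the characteristic function. However, we first replace $|x|^q$ by a minorant with bounded spectrum which agrees with $|x|^q$ on a lattice. This loses nothing for even random walks and removes all high frequencies. It also lets us keep the sign of the characteristic function, which distinguishes even lengths from odd ones.

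The second proposition reduces normed spaces to the line. By duality, every $f$ as above can be written as
\begin{equation}\label{eq:f}
f=\max_{a\in A}S_a,\qquad A=-A\subset\R^N\ \text{finite},
\end{equation}
and conversely. Given $p$ and $q$, we call $f$ \emph{$\eta$-Gaussian} if $A$ contains a unit vector $a$ with $\|a\|_\infty\le\eta$ such that $\|S_a\|_q/\gamma_q$, $\|f\|_q/\gamma_q$ and $\|f\|_p/\gamma_p$ all lie in $[1-\eta,1+\eta]$.

\begin{proposition}\label{prop:vector}
There is an absolute constant $\eta_0>0$ such that $\|f\|_p\le C_{p,q}\|f\|_q$ whenever $p\ge1/\eta_0$, $0<q<2$ and $f$ is $\eta_0$-Gaussian.
\end{proposition}

\noindent The general plan, a rough stability estimate followed by an exact local analysis, is like that of Eskenazis, Nayar and Tkocz \cite{ENT24} for sections of $\ell_p$ balls.

Section \ref{sec:main} derives Theorem \ref{thm:main} from the two propositions, which are proved in Sections \ref{sec:small} and \ref{sec:vector}. Theorem \ref{thm:values} is proved in Section \ref{sec:values}.

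\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The letters $c,C$ denote positive absolute constants which may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$. We have $\gamma_q\asymp1$ for $0<q\le2$, and $\sqrt{p/e}\le\gamma_p=(1+o(1))\sqrt{p/e}$ as $p\to\infty$, where the lower bound holds for all $p$. Coefficient vectors are padded with zeros when necessary. We use the following known facts, with $f$ as in \eqref{eq:f}.

\begin{enumerate}
\item[(F1)] (Hypercontractivity, see \cite{KW92}.) If $1<r<s$, then $\|f\|_s\le\sqrt{(s-1)/(r-1)}\,\|f\|_r$. If $Y$ is real and independent of $\ve_1$, then $\|Y+b\ve_1\|_r^2\le\|Y\|_r^2+(r-1)b^2$ for $r\ge2$. Also, by \eqref{eq:LO}, $\|f\|_2\le2^{1/q}\|f\|_q$ for $0<q\le2$.
\item[(F2)] (Erd\H{o}s \cite{E45}, Kleitman \cite{K70}.) If $k$ of the vectors $v_i$ have norm at least $r$, then $\sum\ve_iv_i$ lies in a given open ball of radius $r$ with probability at most $2^{-k}\binom k{\lfloor k/2\rfloor}\le k^{-1/2}$.
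\item[(F3)] (Talagrand \cite{T88}.) For nonempty $F\subset\{-1,1\}^N$ we have $\PP(\dist(\ve,\conv F)\ge r)\le e^{-r^2/8}/\PP(F)$. Hence, if $h$ is convex and $r$-Lipschitz and $\PP(h\le t)\ge c$, then $\E h\le t+Cr$.
\item[(F4)] (Augeri \cite[Proposition 2.4]{A21}.) For every finite $V\subset\R^N$,
\[
\log\E\exp\max_{\xi\in V}\big(S_\xi-\log\E e^{S_\xi}\big)\le C\,\E\max_{\xi\in V}S_\xi .
\]
\item[(F5)] (Eaton \cite{E70}, Komorowski \cite{K88}.) For $p\ge3$, $\E|S_a|^p$ is a Schur-concave function of $(a_i^2)_i$.
\end{enumerate}

Let $r=\max_{a\in A}|a|$. Then (F4) with $V=\lambda A$ gives $\E e^{\lambda(f-C\E f)}\le e^{\lambda^2r^2/2}$. Using $x_+^p\le(p/(e\lambda))^pe^{\lambda x}$ with $\lambda=\sqrt p/r$, we obtain
\begin{equation}\label{eq:weak}
\|f\|_p\le C\,\E f+\gamma_p\max_{a\in A}|a|,\qquad p\ge1 .
\end{equation}

The next two lemmas correspond to the two terms of $D_{p,q}$.

\begin{lemma}\label{lem:two}
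If $q$ is sufficiently small, $2\le p\le5^{1/q}$ and $\E f^q\le0.51\|f\|_2^q$, then $\|f\|_p\le2^{1/q-1/p}\|f\|_q$.
\end{lemma}

\begin{lemma}\label{lem:rough}
Let $0<q<2\le p$ and suppose that $D=D_{p,q}$ is sufficiently large. If $\|f\|_2\le D^{0.99}\|f\|_q$ and $\|f\|_p\ge D\|f\|_q>0$, then a positive multiple of $f$ is $D^{-c}$-Gaussian.
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $q<2$. The case $q=2$ then follows by a limit, since $\|S_n\|_q/\sqrt n\to1$ uniformly in $n$ as $q\to2$. By \eqref{eq:LO} we may also assume $p\ge2$. With $D=D_{p,q}$ we then have
\begin{equation}\label{eq:D}
p\le eD^2,\qquad 2^{1/q}\le\sqrt2\,D ,
\end{equation}
so $D$ is as large as we wish when $\Lambda$ is large. It suffices to consider $f$ with $\|f\|_p>D\|f\|_q$.

\smallskip
\noindent\emph{Case 1.} Suppose that $\|f\|_2>D^{0.99}\|f\|_q$. By (F1), $D^{0.99}\le2^{1/q}$. Hence $q$ is small, and $p\le5^{1/q}$ by \eqref{eq:D}. Moreover,
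\[
\E f^q\le D^{-0.99q}\|f\|_2^q\le2^{-0.99(1-q/2)}\|f\|_2^q\le0.51\|f\|_2^q .
\]
By Lemma \ref{lem:two}, this case cannot occur.

\smallskip
\noindent\emph{Case 2.} Suppose that $\|f\|_2\le D^{0.99}\|f\|_q$. Then $\|f\|_p\ge D^{0.01}\|f\|_2$, so $p$ is large by (F1). By Lemma \ref{lem:rough} we may assume that $f$ is $D^{-c}$-Gaussian, and $D^{-c}\le\min\{\delta_0q,\eta_0\}$ by \eqref{eq:D}. If $A=\{\pm a\}$, Proposition \ref{prop:small} gives $\|f\|_p\le B_{p,q}\|f\|_q$. Thus $C_{p,q}=B_{p,q}$. For general $A$, Proposition \ref{prop:vector} gives $\|f\|_p\le C_{p,q}\|f\|_q$. Thus $K_{p,q}=C_{p,q}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:two}}
Let $\|f\|_2=1$ and $r=0.99^{1/q}$. By Markov's inequality, $\PP(f\le r)>0.48>3/8$. By (F2), at most two of the $v_i$ have norm greater than $r$, so we may assume $\|v_i\|\le r$ for $i\ge3$. Put
\[
x=v_1+v_2,\qquad y=v_1-v_2,\qquad Y=\sum_{i\ge3}\ve_iv_i .
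\]
The law of $f$ is the average of the laws of $\|x+Y\|$ and $\|y+Y\|$. After changing the sign of $v_2$ if necessary, $\PP(\|y+Y\|\le r)\ge0.48$.

Let $\xi$ be a functional of norm one. The sum $\xi(Y)$ has coefficients bounded by $r$, and lies in an interval of length $2r$ with probability at least $0.48$. By the Berry--Esseen theorem, its standard deviation is at most $Cr$. So $\|y+Y\|$ is a convex $Cr$-Lipschitz function of the signs, and (F3) gives $\E\|y+Y\|\le Cr$. Since $\|y+Y\|$ has the law of $\|\ve_1y+Y\|$, we can apply (F1) to it, and
\[
(\E\|Y\|^2)^{1/2}\le z:=(\E\|y+Y\|^2)^{1/2}\le Cr .
\]
For small $q$ it follows that $z\le1/4$ and $\|x\|\ge1$. We now rescale so that $\|x\|=1$. Then still $z\le1/4$, and $\|f\|_2\le1$.

We have $\frac12(|1+u|^q+|1-u|^q)\ge1-u^2$ for all real $u$. Applying a functional which norms $x$, we get $\E\|x+Y\|^q\ge1-z^2$. By (F1), $\E\|y+Y\|^q\ge z^q/2$. Therefore
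\[
2\E f^q\ge1-z^2+z^q/2\ge1+z^q/4 .
\]
The hypothesis now gives $z^q\le0.08$, so $4pz\le4\cdot0.4^{1/q}\le1$. For $q\le1/4$ we conclude from (F1) that
\[
(2\E f^p)^{1/p}\le1+2\sqrt p\,z\le1+\sqrt z\le1+\frac{z^q}{4q}\le\Big(1+\frac{z^q}4\Big)^{1/q}\le(2\E f^q)^{1/q}.
\]
This is the assertion.\qed

\subsection{A minorant with bounded spectrum}
Fix $0<q<2$ and write
\[
g(t)=e^{-t^2/2},\qquad \zeta=\zeta(1+q)\asymp\frac1q,\qquad \kappa_q=\frac{2^{q/2}}{\Gamma(1-q/2)}\asymp2-q .
\]
For $0<u\le1$ define
\begin{align*}
H(u)&=\sum_{j\ge1}j\big[(j-1+u)^{-1-q}-(j+1-u)^{-1-q}\big],\\
R(u)&=H(u)-u^{-1-q}=\sum_{j\ge1}\big[(j+1)(j+u)^{-1-q}-j(j+1-u)^{-1-q}\big].
\end{align*}
The following properties are checked term by term. We have $H\ge0$, $|R|\le4\zeta$ and $\int_0^1R=1/q$. On $[0,\frac12]$, the function $R$ is nonnegative and decreasing, $H(1-u)\le C\zeta u$, and
\[
Z(u):=R(u)+H(1-u)=\sum_{j\ge1}\big[(j+u)^{-1-q}+(j-u)^{-1-q}\big]
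\]
is increasing, with $2\zeta=Z(0)\le Z(u)\le C\zeta$.

For $T>0$ let $H_T(t)=T^{-1-q}H(t/T)$, and define $R_T$ and $Z_T$ in the same way. For a bounded function $\psi$ on $[0,T]$ with $\psi(t)=1+O(t^2)$, put
\[
J_T(\psi)=\int_0^T\psi R_T\dd t-\int_0^\infty\big(g-\psi\1_{[0,T]}\big)\frac{\mathrm dt}{t^{1+q}} .
\]
Since $J_T(\psi_1)-J_T(\psi_2)=\int_0^T(\psi_1-\psi_2)H_T\dd t$, the functional $J_T$ is monotone. Finally, let
\[
m_q(X)=\E|X|^q/\gamma_q^q,\qquad \vp_a(t)=\prod_i\cos(a_it).
\]

\begin{lemma}\label{lem:minorant}
For all $a$ and $T>0$ we have $1-m_q(S_a)\le q\kappa_qJ_T(\vp_a)$. Equality holds if $S_a$ takes values in $\frac{2\pi}T\Z$.
\end{lemma}

This comes from the Beurling--Selberg theory of one-sided approximation. See \cite{CLV13} for power functions and \cite[Lemma 9]{CCM19} for the majorant of the Poisson kernel used below. We include the short proof.

\begin{proof}
For $\lambda>0$ and $0\le t\le T$ let
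\[
k_\lambda(t)=\frac{\sinh\lambda(T-t)}{\cosh\lambda T-1}=\sum_{j\ge1}j\big[e^{-\lambda((j-1)T+t)}-e^{-\lambda((j+1)T-t)}\big].
\]
Direct integration gives
\[
\int_0^Tk_\lambda(t)\cos(xt)\dd t=\frac{\lambda}{\lambda^2+x^2}\cdot\frac{\cosh\lambda T-\cos xT}{\cosh\lambda T-1}\ge\int_0^\infty e^{-\lambda t}\cos(xt)\dd t,
\]
with equality for $x\in\frac{2\pi}T\Z$. Subtract this from the equality at $x=0$, and integrate against $\lambda^q\dd\lambda/\Gamma(1+q)$. The result is
\[
\int_0^T(1-\cos xt)H_T(t)\dd t\le\int_0^\infty\frac{1-\cos xt}{t^{1+q}}\dd t=\frac{|x|^q}{q\kappa_q\gamma_q^q},
\]
where the last constant is determined by $\int_0^\infty(1-g)t^{-1-q}\dd t=1/(q\kappa_q)$. Put $x=S_a$ and take expectations. Since $\int_0^TR_T\dd t=\int_T^\infty t^{-1-q}\dd t$, the left side becomes $1/(q\kappa_q)-J_T(\vp_a)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rough}}
Let $k=\lceil D^{0.01}\rceil$. Then $\|f\|_2\le2\|f\|_p/k$, and $q\sqrt k\ge D^{c}$ by \eqref{eq:D}. Write each $a\in A$ as $a'+a''$, where $a'$ consists of $k$ coordinates of largest modulus. Since $|S_{a'}|\le\sqrt k|a|\le\sqrt k\|f\|_2$, inequality \eqref{eq:weak} applied to $\max_a|S_{a''}|$ gives
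\[
\|f\|_p\le C\sqrt k\,\|f\|_2+\gamma_p\max_{a\in A}|a''| .
\]
Choose $a$ attaining this maximum, and normalize so that $|a''|=1$. As $D\ge\gamma_p/\gamma_q$, we get
\begin{equation}\label{eq:chain}
\frac{\|S_a\|_q}{\gamma_q}\le\frac{\|f\|_q}{\gamma_q}\le\frac{\|f\|_p}{\gamma_p}\le1+\frac C{\sqrt k}.
\end{equation}

Let $b=\|a''\|_\infty$. By (F2), $\PP(|S_a|\le y)\le(1+y/b)/\sqrt k$. Integrating the tail of $|S_a|$ over $0<y<b\sqrt k$ gives
\[
\E|S_a|^q\ge(b\sqrt k)^q\Big(\frac1{1+q}-\frac1{\sqrt k}\Big)\ge(cb\sqrt k)^q .
\]
By \eqref{eq:chain}, $b\le C/\sqrt k$.

Now take $T=\pi/(2b)\ge1$. On $[0,T]$ we have $\vp_a\le|\vp_{a'}|g$. For $t\le\min\{1,1/|a'|\}$ we have $|\vp_{a'}(t)|\le1-|a'|^2t^2/4$. Hence
\[
J_T(\vp_a)\le J_T(|\vp_{a'}|g)\le C\zeta b-\frac{c\min\{|a'|^2,1\}}{2-q},
\]
and Lemma \ref{lem:minorant} gives $m_q(S_a)\ge1+cq\min\{|a'|^2,1\}-C/\sqrt k$. Comparing with \eqref{eq:chain}, we obtain
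\[
|a'|^2\le\frac C{q\sqrt k},\qquad\frac{\|S_a\|_q}{\gamma_q}\ge1-\frac C{q\sqrt k}.
\]
Together with \eqref{eq:chain}, this shows that $f/|a|$ is $D^{-c}$-Gaussian.\qed

\section{Proof of Proposition \ref{prop:small}}\label{sec:small}

In this section $a_1\ge a_2\ge\ldots\ge0$ and $|a|=1$. We write $\sigma_n=a_1^2+\ldots+a_n^2$ and $W_n=S_n/\sqrt n$. We need one lemma for each of the two moments.

\begin{lemma}\label{lem:low}
For every sufficiently large $\ell$ there is $\delta>0$ such that, if $0<q<2$ and $a_1\le\delta q$, then for some even $n$
\[
1-m_q(S_a)\le\sigma_n^\ell\,\big(1-m_q(W_n)\big).
\]
\end{lemma}

\begin{lemma}\label{lem:high}
Let $p$ be sufficiently large and $n\ge p$. For $0\le\sigma\le1$, with $G$ independent of $W_n$, put
\[
\alpha_n(\sigma)=\log\gamma_p-\log\|\sqrt\sigma\,W_n+\sqrt{1-\sigma}\,G\|_p .
\]
Then $\alpha_n'(\sigma)\asymp p\sigma/n$. If $p\to\infty$ and $p/n\to0$, then $\alpha_n(1)=(1+o(1))\frac p{12n}$.
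\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:small}, assuming Lemmas \ref{lem:low} and \ref{lem:high}]
Equalize the first $n$ coefficients and split the others into small pieces. By (F5), this shows that $\|S_a\|_p\le\gamma_pe^{-\alpha_n(\sigma_n)}$. For $n\ge p$, Lemma \ref{lem:high} gives $\alpha_n(\sigma)\asymp p\sigma^2/n$. So $\sigma\alpha_n'(\sigma)\le\ell\alpha_n(\sigma)$, and hence $\alpha_n(\sigma)\ge\sigma^\ell\alpha_n(1)$, for an absolute constant $\ell$. We take $\ell\ge3$ and large enough for Lemma \ref{lem:low}. Let $n$ be given by that lemma, and let $\theta=\sigma_n^\ell$.

Suppose that $n\ge p$. Since $m_q(S_a)\ge1-\theta+\theta m_q(W_n)\ge m_q(W_n)^\theta$, we have
\[
\|S_a\|_q\ge\gamma_q^{1-\theta}\|W_n\|_q^\theta,\qquad\|S_a\|_p\le\gamma_p^{1-\theta}\|W_n\|_p^\theta .
\]
Thus $\|S_a\|_p\le B_{p,q}\|S_a\|_q$.

Suppose that $n<p$. Using the index $\lceil p\rceil$ in place of $n$, we get $\|S_a\|_p\le\gamma_pe^{-c\sigma_n^2}$. By \eqref{eq:flat} and \eqref{eq:LU} below, $1-m_q(W_n)\le C/\sqrt n$. Since $\sigma_n/n\le a_1^2$, it follows that
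\[
1-m_q(S_a)\le C\sigma_n^3/\sqrt n\le C\sigma_n^2a_1\le C\delta_0q\sigma_n^2 .
\]
So $\|S_a\|_q\ge\gamma_qe^{-C\delta_0\sigma_n^2}$, and for small $\delta_0$ we get $\|S_a\|_p/\|S_a\|_q\le\gamma_p/\gamma_q$.
\end{proof}

\subsection{Even random walks}
Let $n$ be even and $T_n=\pi\sqrt n$. Put $\psi_n(t)=\cos^n(t/\sqrt n)$ for $0\le t\le T_n/2$, and $\psi_n(t)=0$ for larger $t$. The variable $W_n$ takes values in $\frac{2\pi}{T_n}\Z$, and its characteristic function equals $\psi_n(t)+\psi_n(T_n-t)$ on $[0,T_n]$. By the equality case of Lemma \ref{lem:minorant},
\begin{equation}\label{eq:flat}
1-m_q(W_n)=q\kappa_q(L_n-U_n),\qquad L_n=\int_0^{T_n/2}\psi_nZ_{T_n}\dd t,\qquad U_n=\int_0^\infty\frac{g-\psi_n}{t^{1+q}}\dd t .
\end{equation}
We have $\psi_n(t)=g(t)e^{-n\lambda(t^2/n)}$, where $\lambda(x)=-\log\cos\sqrt x-x/2$ for $x<\pi^2/4$ and $\lambda(x)=\infty$ otherwise. The Taylor series $\lambda(x)=x^2/12+\ldots$ has nonnegative coefficients, and $\lambda(x)\le x^2$ on $[0,1]$. Hence
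\begin{equation}\label{eq:psi}
\psi_n(t)\ge g(t)e^{-t^4/n}\quad(t^2\le n),\qquad 0\le g(t)-\psi_n(t)\le\frac{t^4}ng(t)\quad(t\ge0),
\end{equation}
and
\begin{equation}\label{eq:LU}
L_n\asymp\zeta\,n^{-(1+q)/2},\qquad U_n\asymp1/n .
\end{equation}
On $(0,\pi^2/4)$ we also have
\[
x\frac{\mathrm d}{\mathrm dx}\log\big(1-e^{-n\lambda(x)}\big)=\frac{nx\lambda'(x)}{e^{n\lambda(x)}-1}\le\frac{2x\lambda'(x)}{e^{2\lambda(x)}-1}.
\]
The right side has limits $2$ and $0$ at the endpoints, so it is bounded by an absolute constant $\ell_0$. Therefore, for $0\le\sigma\le1$ and $t\ge0$,
\begin{equation}\label{eq:star}
g(t)-\psi_n(\sqrt\sigma\,t)e^{-(1-\sigma)t^2/2}=g(t)\big(1-e^{-n\lambda(\sigma t^2/n)}\big)\ge\sigma^{\ell_0}\big(g(t)-\psi_n(t)\big).
\end{equation}

\subsection{Proof of Lemma \ref{lem:low}}
Let $\ell\ge\ell_0+1$ and $M=4(\ell+1)$. In this proof constants may depend on $\ell$, and $o(1)$ denotes a quantity tending to zero as $\delta\to0$, uniformly in $a$ and $q$. Note that $\zeta\le C/a_1$.

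Choose an even $n\ge2$ which maximizes $\sigma_n^M/n$, and put
\[
\sigma=\sigma_n,\qquad\tau=1-\sigma,\qquad s=n\sigma^{-M/2},\qquad T=\pi\sqrt s,\qquad t_1=\frac\pi{2a_1},
\]
\[
\Delta=\sum_ia_i^4-\frac{\sigma^2}n=\sum_{i\le n}\Big(a_i^2-\frac\sigma n\Big)^2+\sum_{i>n}a_i^4 .
\]
Since $a_1^2\ge\sigma/n\ge1/s$, we have $t_1\le T_n/(2\sqrt\sigma)\le T/2$. In particular $t_1$ and $T$ are large, although $n$ need not be. By the choice of $n$,
\begin{equation}\label{eq:regular}
\sigma_k\le\sqrt\sigma\,(k/s)^{1/M}\qquad\text{for all even }k .
\end{equation}
We compare $\vp=\vp_a$ with
\[
\Theta(t)=\Psi(t)+\psi_n(T-t)+C_1\tau e^{-(T-t)^2/4}\1_{\{t\ge T/2\}},\qquad\Psi(t)=\psi_n(\sqrt\sigma\,t)e^{-\tau t^2/2}.
\]
We claim that, for a suitable constant $C_1$,
\begin{equation}\label{eq:claim}
\int_{t_1}^T(\vp-\Theta)_+H_T\dd t=o(1)\Big(\Delta+\frac{\sigma^\ell\tau}n\Big).
\end{equation}

\smallskip
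\noindent\emph{Step 1: the claim implies the lemma.} On $[0,t_1)$ we expand $\log\vp$ in a power series and use $\sum_ia_i^{2j}\ge\sigma^j/n^{j-1}$ for $j\ge3$. This gives $\vp(t)\le\Psi(t)e^{-\Delta t^4/12}$. So $\vp\le\Theta$ on $[0,t_1]$, and $\int_0^1(\Theta-\vp)H_T\dd t\ge c\Delta$. By \eqref{eq:claim},
\begin{equation}\label{eq:J1}
J_T(\vp)\le J_T(\Theta)+o(1)\frac{\sigma^\ell\tau}n .
\end{equation}
Let $L=\int_0^{T_n/2}\psi_nZ_T\dd t$. Then $L\ge c\zeta T^{-1-q}$. Since $Z$ is increasing, we also have $L\le(T_n/T)^{1+q}L_n\le\sigma^{\ell+1}L_n$. The function $\Psi$ vanishes beyond $T/2$, and $R_T$ is nonnegative and decreasing on $[0,T/2]$. Hence $\int\Psi R_T\le\sigma^{-1/2}\int\psi_nR_T$, and
\[
\int_0^T\Psi R_T\dd t+\int_0^T\psi_n(T-t)H_T(t)\dd t\le\sigma^{-1/2}L .
\]
The last term of $\Theta$ contributes at most $C\tau\zeta T^{-2-q}\le\tau L/2$. As $\sigma^{-1/2}+\tau/2\le\sigma^{-1}$, we get from \eqref{eq:star} and \eqref{eq:LU} that
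\[
J_T(\Theta)\le\sigma^\ell L_n-\sigma^{\ell-1}U_n\le\sigma^\ell(L_n-U_n)-c\,\frac{\sigma^\ell\tau}n .
\]
By \eqref{eq:J1}, $J_T(\vp)\le\sigma^\ell(L_n-U_n)$. Lemma \ref{lem:minorant} and \eqref{eq:flat} now give the assertion.

\smallskip
\noindent\emph{Step 2: the positive values of $\vp$.} Let $t_1<t\le T$ and $\vp(t)>0$. Write $ta=\pi z+r$ with $z$ an integer vector and $|r_i|<\pi/2$. Then $\vp(t)=(-1)^{\sum z_i}\prod\cos r_i$. Hence $k=|z|^2$ is \emph{even}, and $\vp(t)\le e^{-|r|^2/2}$. Since $z_1\ge z_2\ge\ldots\ge0$ and $z_1\ge1$, we have $k\ge2$, and $z$ is supported on the first $k$ coordinates. Thus $\scal az\le\sqrt{k\sigma_k}$. With $y=\pi\sqrt k$, this gives
\begin{equation}\label{eq:r}
|r|^2\ge t^2-2ty\sqrt{\sigma_k}+y^2\ge(t-y)^2+ty(1-\sigma_k).
\end{equation}
If $y\le T$, then $1-\sigma_k\ge c(\tau+1-y/T)$ by \eqref{eq:regular}. Put $v=T-t$. For a sufficiently small constant $\rho\in(0,\frac14)$ we obtain
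\begin{equation}\label{eq:cases}
|r|^2\ge\begin{cases}
ct^2&\text{if }v\ge\rho T,\\
v^2+2v(y-T)&\text{if }v\le\rho T,\ y\ge T,\\
v^2+cT(T-y)+c\tau T^2&\text{if }v\le\rho T,\ y\le T.
\end{cases}
\end{equation}
For the first line, use the first term in \eqref{eq:r} if $|t-y|\ge\rho t/2$. Otherwise $t/2\le y\le(1-\rho/2)T$, and we use the second term. The second line follows from $|r|\ge y-t$. For the third line, if $y\le T/2$, then $(t-y)^2\ge v^2+T^2/8$. If $y\ge T/2$, then $(t-y)^2\ge v^2-2\rho T(T-y)$ and $ty\ge T^2/4$, which suffices for small $\rho$.

\smallskip
\noindent\emph{Step 3: proof of \eqref{eq:claim}.} Fix $c_1\in(0,1)$ so small that $n\tau<c_1$ implies $s\le n+1$. Note that $H_T\le C\zeta\le C/a_1$ on $[t_1,T]$.

\smallskip
\noindent\emph{Case 1.} Suppose that $n\tau\ge c_1$. For $v\le\rho T$, \eqref{eq:cases} and \eqref{eq:psi} give
\[
\vp(t)\le g(v)\le\psi_n(v)+\frac Cne^{-v^2/4}\le\Theta(t),
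\]
provided that $C_1$ is large enough. For the remaining $t$ we have $\vp(t)\le e^{-ct^2}$. So the integral in \eqref{eq:claim} is at most $Ce^{-c/a_1^2}$. On the other hand, either $\Delta\ge a_1^4/2$, or $1/n\ge a_1^4/2$ and then $\sigma^\ell\tau/n\ge c_1a_1^{2\ell}/n^2\ge ca_1^{2\ell+8}$. This proves \eqref{eq:claim}.

\smallskip
\noindent\emph{Case 2.} Suppose that $n\tau<c_1$. Then $n\le s\le n+1$, and $n\ge1/(2a_1^2)$ is large. We first show that
\begin{equation}\label{eq:end}
\vp(t)\le\psi_n(v)\qquad\text{for }0\le v\le n^{1/8}.
\end{equation}
We may assume $\vp(t)>0$. By \eqref{eq:cases}, $|r|^2\ge v^2+c$ if $k\le n-2$, and $|r|^2\ge v^2+cv/\sqrt n$ if $k\ge n+2$. In both cases $|r|^2\ge v^2+2v^4/n$, and \eqref{eq:end} follows from \eqref{eq:psi}. Since $k$ is even, only $k=n$ remains. Then $r_i=ta_i$ for $i>n$. Let $u=(\sum_{i\le n}r_i^2)^{1/2}$. By concavity of $\log\cos\sqrt x$,
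\[
\vp(t)\le\psi_n(u)e^{-\tau t^2/2}.
\]
If $u\ge v$ we are done. If $u<v$, then $u^2+\tau t^2=|r|^2\ge v^2+c\tau t^2$ by \eqref{eq:cases}. The derivative of $-\log\psi_n(\sqrt x)$ is $\frac12+o(1)$ for $x\le n^{1/4}$, so
\[
\log\frac{\psi_n(u)}{\psi_n(v)}\le\Big(\frac12+o(1)\Big)(1-c)\tau t^2\le\frac{\tau t^2}2 .
\]
This proves \eqref{eq:end}.

It remains to integrate over $I=[t_1,T-n^{1/8}]$. There $\vp(t)\le e^{-ct^2}+e^{-v^2/2}$ by \eqref{eq:cases}, so the integral is at most $Ce^{-c/\sqrt{a_1}}$. This is enough if $\Delta\ge a_1^8$.

Suppose that $\Delta<a_1^8$. Then $a_1^2-\sigma/n\le a_1^4$, so $a_1^2\le2/n$, and $|a_i^2-1/n|\le5/n^2$ for all $i\le n$. For $t\in I$, consider
\[
F(x)=\prod_{i\le n}\cos(t\sqrt{x_i})\qquad\text{on the cube }\ |x_i-1/n|\le5/n^2 .
\]
Every argument $t\sqrt{x_i}$ lies in $[1,\pi-cn^{-3/8}]$, so every factor has modulus at most $e^{-cn^{-3/4}}$. Hence all first and second partial derivatives of $F$ are bounded by $n^Ce^{-cn^{1/4}}$. At the centre of the cube the first derivatives are all equal, and $\sum_{i\le n}(a_i^2-1/n)=-\tau$. Taylor's formula gives
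\[
\vp(t)\le|F(a_1^2,\ldots,a_n^2)|\le\psi_n(t)+\psi_n(T_n-t)+(\Delta+\tau)n^Ce^{-cn^{1/4}} .
\]
Here $\psi_n(t)\le\Psi(t)$, since $\lambda$ is increasing. Since $0\le T-T_n\le C\sqrt n\,\tau$, the mean value theorem gives $\psi_n(T_n-t)\le\psi_n(T-t)+\tau n^Ce^{-cn^{1/4}}$ on $I$. Therefore the integral in \eqref{eq:claim} is at most $(\Delta+\tau)n^Ce^{-cn^{1/4}}$. As $\sigma\ge1/2$, the claim follows.\qed

\subsection{Proof of Lemma \ref{lem:high}}
Let $X=\sqrt\sigma\,W_n+\sqrt{1-\sigma}\,G$, $b=\sqrt{\sigma/n}$, $Y=X-b\ve_1$ and $\Phi(x)=|x|^p$. Let $U$ and $V$ be independent of $Y$, with densities $\frac12$ and $\frac34(1-v^2)$ on $[-1,1]$. As in \cite[Lemma 4]{BMNO}, $\E\ve_1\Phi'(X)=b\,\E\Phi''(Y+bU)$. Together with Gaussian integration by parts and the error formula for the trapezoidal rule, this gives
\[
\frac{\mathrm d}{\mathrm d\sigma}\E\Phi(X)=\frac12\E\big[\Phi''(Y+bU)-\Phi''(Y+b\ve_1)\big]=-\frac{b^2}6\E\Phi^{(4)}(Y+bV).
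\]
Thus
\begin{equation}\label{eq:alpha}
\alpha_n'(\sigma)=\frac{(p-1)(p-2)(p-3)\sigma}{6n}\cdot\frac{\E|Y+bV|^{p-4}}{\E|X|^p}.
\end{equation}
By \cite[Proposition 3]{BMNO} and (F5),
\begin{equation}\label{eq:sandwich}
e^{-r/(2n)}\gamma_r\le\|W_n\|_r\le\|X\|_r\le\gamma_r,\qquad r\ge3 .
\end{equation}
So $\|X\|_{p-4}^2\asymp\|X\|_p^2\asymp p$. By (F1), $\|X\|_{p-4}\ge(1-C/p)\|X\|_p$, and hence $\E|X|^{p-4}\asymp p^{-2}\E|X|^p$. By (F1) again, $\|Y\|_{p-4}^2\ge\|X\|_{p-4}^2-p/n$. With convexity, this gives
\[
e^{-Cp/n}\E|X|^{p-4}\le\E|Y|^{p-4}\le\E|Y+bV|^{p-4}\le\E|X|^{p-4}.
\]
The first assertion now follows from \eqref{eq:alpha}.

If $p\to\infty$ and $p/n\to0$, then \eqref{eq:sandwich} gives $\log\E|X|^r=\frac r2\log\frac re+o(p)$, uniformly in $\sigma$ and in $r\in[p/2,2p]$. The left side is convex in $r$, so its slope on $[p-4,p]$ is $\frac12\log p+o(1)$. Hence $\alpha_n'(\sigma)=(1+o(1))p\sigma/(6n)$, and we integrate over $\sigma$.\qed

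\section{Proof of Proposition \ref{prop:vector}}\label{sec:vector}

Consider any sequence of triples $(p,q,f)$ such that $p\to\infty$ and $f$ is $o(1)$-Gaussian. It suffices to prove the inequality far along this sequence. We shall find $S=S_{a^*}$ with $a^*\in A$, and a number $\delta=o(1)$, such that
\begin{equation}\label{eq:goal}
\|S\|_q\le e^{-\delta/8}\|f\|_q,\qquad\|f\|_p\le(1+o(\delta))\|S\|_p .
\end{equation}
Then eventually $\|f\|_p/\|f\|_q\le\|S\|_p/\|S\|_q\le C_{p,q}$.

\subsection{The choice of $a^*$}
Let $\omega(y)=\min\{y,1/y\}$ and $\delta(a)=\E(f-|S_a|)\omega(f)$ for $a\in A$. For $0\le x\le y$, the quantity $(y-x)\omega(y)$ is nondecreasing in $y$, and
\[
y^q-x^q\ge\min\{q,1\}(y-x)y^{q-1}\ge\frac q2(y-x)\omega(y).
\]
Since $\E f^q\le4$, it follows that
\begin{equation}\label{eq:qgain}
\|S_a\|_q\le e^{-\delta(a)/8}\|f\|_q .
\end{equation}
Let $a^0$ be the unit vector from the definition of an $\eta$-Gaussian function. By \eqref{eq:qgain}, $\delta(a^0)\to0$, so $f-|S_{a^0}|\to0$ in probability.

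Let $a^*$ be a vector of largest Euclidean norm in $A$. Since $|S_{a^*}|\le f$, the Paley--Zygmund inequality shows that $|a^*|$ is bounded. So the variables $S_{a^*}^2-S_{a^0}^2$ have bounded moments of every fixed order. Their means are nonnegative, and their positive parts tend to zero in probability. Hence they tend to zero in $L_2$. Therefore $|a^*|\to1$ and $\E S_{a^*}^4\to3$, and the formula $\E S_a^4=3|a|^4-2\sum a_i^4$ shows that $\|a^*\|_\infty\to0$. Moreover, $f-|S_{a^*}|\to0$ in probability.

We rescale $f$ by a factor $1+o(1)$ so that $|a^*|=1$, and put $S=S_{a^*}$ and $\delta=\delta(a^*)$. By bounded convergence $\delta\to0$, and \eqref{eq:qgain} gives the first half of \eqref{eq:goal}. We may assume $\delta>0$, since otherwise $f=|S|$.

\subsection{Vectors near $a^*$ and far from it}
Write each $a\in A$ as
\[
a=(1-\eta)a^*+b,\qquad b\perp a^*,\qquad\eta=\eta(a)\in[0,2].
\]
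For $\delta\le t\le4$ let $A_t=\{a\in A:\eta(a)\le t\}$ and $h_t=\max_{a\in A_t}|S_b|$. The following two lemmas hold far along the sequence.

\begin{lemma}\label{lem:width}
We have $|b|\le Ct$ for $a\in A_t$, and $\E h_t\le Ct$. In particular, $\E f\le C$.
\end{lemma}

\begin{proof}
Uniformly over unit vectors $e\perp a^*$, the variables $S$ and $S_e$ are asymptotically independent. Indeed, the coordinates with $e_i^2>\|a^*\|_\infty$ carry at most $\|a^*\|_\infty$ of the variance of $S$. On the other coordinates, both vectors are uniformly small and their inner product is $o(1)$, so the two-dimensional central limit theorem applies. By the Paley--Zygmund inequality we get
\[
\PP(1\le S\le2,\ S_e\ge\tfrac12)\ge c_0
\]
with an absolute $c_0>0$. Let $C_0=6/c_0$ and $\Omega=\{1\le S\le2,\ f\le S+C_0\delta\}$. By the definition of $\delta$ and Markov's inequality, $\{1\le S\le2\}\setminus\Omega$ has probability at most $3/C_0=c_0/2$. So $\Omega\cap\{S_e\ge\frac12\}$ has probability at least $c_0/2$.

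On $\Omega$ we have $S_b=S_a-S+\eta S\le(C_0+2)t$ for all $a\in A_t$. Taking $e=b/|b|$, we get $|b|\le Ct$. Now (F3) gives $\E\max_{A_t}S_b\le Ct$. This maximum is nonnegative because $a^*\in A_t$, so by symmetry $\E h_t\le2\E\max_{A_t}S_b$. Finally, $f\le|S|+h_2$.
\end{proof}

\begin{lemma}\label{lem:shell}
Let $E_t$ be the event that $S\ge0$ and $f=S_a\ge\sqrt p/10$ for some $a\in A$ with $t/2<\eta(a)\le t$. Then $\PP(E_t)\le2(C\delta/t)^{cp}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:width}, the set $F=\{|S|\le2,\ h_t\le Ct\}$ has probability at least $1/2$ for a suitable $C$. Let $x\in E_t$, let $a$ be the corresponding vector, and put $s=\scal ax\ge\sqrt p/10$. Then $0\le\scal{a^*}x\le s$. Write $x=y+m$, where $y$ is the nearest point of $\conv F$. We have
\[
\|m\|_\infty\le2,\qquad|\scal{a^*}y|\le2,\qquad|\scal{a-a^*}y|\le Ct .
\]
For a large absolute constant $M$ put $\mu=M(3m/s-a^*)$. Then $\|\mu\|_\infty=o(1)$, and
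\begin{align*}
\scal{a-a^*}\mu&\ge M(\eta-Ct/s)\ge Mt/3,\\
\scal{a+a^*}\mu&\ge M(1+\eta-o(1))\ge M/2,\\
\scal a\mu&\le M(4+o(1))\le5M .
\end{align*}
Consider the product measure on $\{-1,1\}^N$ with mean $\mu$. Under it, the variances of $S_a-S$, $S_a+S$ and $S_a$ are at most $Ct^2$, $4$ and $1$. If $M$ is large enough, Chebyshev's inequality shows that the event
\[
S_a-S\ge t,\qquad S_a+S\ge4,\qquad S_a\le6M
\]
has measure at least $1/2$. By the Cauchy--Schwarz inequality, its probability under the uniform measure is at least $\frac14\prod_i(1+\mu_i^2)^{-1}\ge\frac14e^{-|\mu|^2}$. On this event,
\[
(f-|S|)\omega(f)\ge(S_a-|S|)\omega(S_a)\ge\frac t{6M}.
\]
Since $|\mu|^2\le C(1+|m|^2/p)$, we conclude that $\delta\ge cte^{-C|m|^2/p}$. In other words, every $x\in E_t$ satisfies $\dist(x,\conv F)^2\ge cp\log(ct/\delta)$. The lemma follows from (F3).
\end{proof}

\subsection{The $p$th moment}
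Let $L$ be a large absolute constant, and let $f_0=\max_{a\in A_{L\delta}}|S_a|\ge|S|$. We estimate $\E f^{p-1}(f-f_0)$.

On the event $\{f\le\sqrt p/10\}$ we have $f^{p-1}\le(\sqrt p/10)^p\omega(f)$, so this event contributes at most $(\sqrt p/10)^p\delta$. At any other point $x$ with $f>f_0$, one of $\pm x$ belongs to $E_t$ for some $t=2^jL\delta\le4$ with $j\ge1$. On $E_t$ we have $f-f_0\le S_a-S\le h_t$. By H\"older's inequality, (F1) and Lemmas \ref{lem:width} and \ref{lem:shell}, these points contribute at most
\[
2\sum_t\|f\|_{4p}^{p-1}\|h_t\|_4\,\PP(E_t)^{1/2}\le(C\sqrt p)^p\sum_{j\ge1}2^jL\delta\Big(\frac C{2^jL}\Big)^{cp}\le\Big(\frac{\sqrt p}{10}\Big)^p\delta,
\]
if $L$ is large enough and $p$ is large. Since $\|f\|_p\ge\sqrt p/2$, we obtain
\begin{equation}\label{eq:far}
\|f\|_p-\|f_0\|_p\le\frac{\E f^p-\E f_0^p}{\|f\|_p^{p-1}}\le\frac{p\,\E f^{p-1}(f-f_0)}{\|f\|_p^{p-1}}\le\delta .
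\end{equation}

Put $h=h_{L\delta}/\delta$. Then $f_0\le|S|+\delta h$, $\E h\le C$ and $\|h\|_p\le C\sqrt p$. In particular, \eqref{eq:far} gives $\|S\|_p\ge\|f\|_p-o(\sqrt p)=(1-o(1))\gamma_p$.

Fix $u\in(0,1)$. The function $|S|+uh$ is the maximum of $|S_{a^*\pm ub/\delta}|$ over $a\in A_{L\delta}$ and both signs. As $b\perp a^*$ and $|b|\le C\delta$, these coefficient vectors have length at most $1+Cu^2$. So \eqref{eq:weak} gives
\[
\big\||S|+uh\big\|_p\le C+(1+Cu^2)\gamma_p\le(1+Cu^2+o(1))\|S\|_p .
\]
The left side is convex in $u$, and eventually $\delta<u$. Hence
\[
\|f_0\|_p\le\big\||S|+\delta h\big\|_p\le\Big(1+\frac\delta u\big(Cu^2+o(1)\big)\Big)\|S\|_p .
\]
Since $u$ is arbitrary, this and \eqref{eq:far} prove the second half of \eqref{eq:goal}.\qed

\section{Proof of Theorem \ref{thm:values}}\label{sec:values}

For even $n$, write $\alpha_n=\log(\gamma_p/\|W_n\|_p)$ and $\beta_n=\log(\gamma_q/\|W_n\|_q)$. For large $p$, Theorem \ref{thm:main} states that
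\[
K_{p,q}=\frac{\gamma_p}{\gamma_q}\exp\sup_{n\ \mathrm{even}}(\beta_n-\alpha_n).
\]
By Lemma \ref{lem:high} and (F5), $\alpha_n\ge c\min\{1,p/n\}$. Also $\alpha_n\ge\log(\gamma_p/\sqrt n)$, which tends to infinity with $p$ for each fixed $n$.

\smallskip
(a) For $1\le q\le2$, \eqref{eq:flat}, \eqref{eq:LU} and (F1) give $\beta_n\le C/n$. Hence $\beta_n\le\alpha_n$ for all $n$ once $p$ is large.

\smallskip
(b) Let $\rho=(1+q)/2<1$. As $n\to\infty$, dominated convergence gives $L_n=(1+o(1))\sqrt{2\pi}\,\zeta\,T_n^{-1-q}$. So $\beta_n=(1+o(1))b_qn^{-\rho}$ by \eqref{eq:flat} and \eqref{eq:LU}. For fixed large $p$ we have $\alpha_n=O(1/n)$. Thus $\beta_n-\alpha_n$ is eventually positive and tends to zero, and the supremum is attained.

At a maximizer, $\alpha_n<\beta_n$. By the lower bounds on $\alpha_n$, this forces first $n\to\infty$ and then $p/n\to0$ as $p\to\infty$. For any such $n$, written as $n=xn_*$, Lemma \ref{lem:high} gives
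\[
\beta_n-\alpha_n=b_qn_*^{-\rho}\Big((1+o(1))x^{-\rho}-(1+o(1))\frac\rho x\Big).
\]
This also holds for the even integer nearest to $n_*$. The function $x^{-\rho}-\rho/x$ has its unique maximum at $x=1$, with value $1-\rho$, and it tends to $-\infty$ and $0$ at the ends of $(0,\infty)$. Both asymptotic formulas follow.

\smallskip
(c) As $q\to0$ we have $\gamma_q^2\to\vartheta/e$. If $p\ge(1+\epsilon)\vartheta4^{1/q}$, then $\gamma_p/\gamma_q>2^{1/q}$ for small $q$, so the equality fails.

For $p\le2$ the equality is \eqref{eq:LO}. If $2\le p\le(1-\epsilon)\vartheta4^{1/q}$ and $q$ is small, then $\gamma_p/\gamma_q\le(1-\epsilon/3)2^{1/q-1/p}$, so $D=D_{p,q}=2^{1/q-1/p}$. Suppose that $\|f\|_p>D\|f\|_q$. As in the proof of Theorem \ref{thm:main}, a multiple of $f$ is $D^{-c}$-Gaussian. Then $\|f\|_p/\|f\|_q\le(1+CD^{-c})\gamma_p/\gamma_q<D$ for small $q$, which is a contradiction.\qed

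\end{document}
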